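\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thr}{Theorem}
\newtheorem{propo}[thr]{Proposition}
\newtheorem{coro}[thr]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\Adm}{{\rm Adm}}
\newcommand{\Fl}{{\rm Fl}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\RH}{{\rm RH}}
\newcommand{\inv}{{\rm inv}}
\newcommand{\Waff}{W_{\rm aff}}
\newcommand{\Wt}{\widetilde W}

\title[Special fibers of local models]{The Cohen-Macaulay property for Witt vector Schubert varieties and special fibers of local models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
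\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a $p$-adic field, equipped with a parahoric subgroup, and let $\mu$ be a conjugacy class of geometric coweights of $G$. These data determine a local model $M_\mu$. When they come from a Shimura variety, $\mu$ is minuscule and $M_\mu$ is a projective scheme which describes the singularities of the reduction modulo $p$. For arbitrary $\mu$, Scholze and Weinstein \cite{SW} define $M_\mu$ as a v-sheaf and use it to define integral moduli spaces of $p$-adic shtukas.

By a theorem of Ansch\"utz, Gleason, Louren\c{c}o and Richarz \cite{AGLR}, the geometric special fiber of $M_\mu$ is always a perfect scheme, the {\em admissible locus}. It is the union of the Schubert varieties in the Witt vector affine flag variety \cite{Zhu}, \cite{BS} which are indexed by the set $\Adm(\mu)$ of Kottwitz and Rapoport \cite{KR}. Haines and Ng\^o \cite{HN} began the study of this set for non-minuscule $\mu$. For ${\rm GL}_n$ at Iwahori level, their main theorem says that the admissible locus consists of the periodic chains of lattices over the Witt vectors in which each lattice has position at most $\mu$ relative to the corresponding standard lattice.

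The subject of this paper is the question {\em whether these special fibers, and the Schubert varieties they are made of, are Cohen-Macaulay}. For a perfect scheme this means that the local cohomology of every local ring vanishes below the dimension.

In equal characteristic the answer is known. For Schubert varieties it comes from Frobenius splitting, see \cite{Ram}, \cite{Fal}, \cite{PR}. For local models the question goes back to G\"ortz \cite{Goertz}. It was answered under mild hypotheses in \cite{HR} and \cite{FHLR}, and by means of shellability by He, Schremmer and Yu \cite{HSY}. These results also cover minuscule $\mu$ in mixed characteristic, because the admissible locus is then isomorphic to one in equal characteristic \cite{AGLR}.

For general Witt vector Schubert varieties no such comparison is available, and no Frobenius split model of finite type is known. Zhu \cite[Appendix B]{Zhu} conjectured that certain natural models of the Schubert varieties in the affine Grassmannian are Cohen-Macaulay. Cass and Louren\c{c}o \cite{CL} took up the intrinsic question for the perfect schemes. They proved the Cohen-Macaulay property, together with stronger ones, for sufficiently small Schubert varieties. To our knowledge the general case has remained open, even for ${\rm GL}_n$. Our main result settles it, for every $G$ and every $p$.

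\begin{thr}
Every Schubert variety in a Witt vector partial affine flag variety is Cohen-Macaulay.
\end{thr}

The same method applies to the whole special fiber.

\begin{thr}
For every coweight $\mu$ and every parahoric level, the admissible locus is equidimensional and Cohen-Macaulay.
\end{thr}

No splitting enters the proofs. We deduce both theorems from the following statement, in which a {\em variety} is the perfection of a quasi-projective scheme over $\overline{\FF}_p$.

\begin{propo}
Let $f:U\to Y$ and $f':U'\to Y$ be affine morphisms of varieties, with $U$ and $U'$ of the same pure dimension. Suppose that $U'$ is Cohen-Macaulay and that $Rf_!\FF_p\cong Rf'_!\FF_p$. Then $\dim f(Z)<\dim Z$ for every irreducible component $Z$ of the non-Cohen-Macaulay locus of $U$.
\end{propo}

Proposition 3 is a form of the exactness of $Rf_!$ on perverse $\FF_p$-sheaves, for which see \cite{BBLSZ}; we include a direct proof. The new step is the choice of $U$. We take the twisted product of the singular variety with the Iwahori orbit of a very distant alcove. Since the affine line has no compactly supported cohomology with coefficients in $\FF_p$, nearly all fibers of the convolution map become invisible, and what remains is the direct image from a {\em smooth} variety $U'$. On the other hand, the galleries in a given direction of Haines and Ng\^o allow us to place the distant alcove so that a prescribed component $Z$ is not contracted. Hence there is no such component.

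Convolution with distant alcoves is a device we borrow from Arkhipov and Bezrukavnikov \cite{AB}. The identities we need are geometric relatives of Ollivier's inverse Satake isomorphism modulo $p$ \cite{Oll}. Perverse $\FF_p$-sheaves on Schubert varieties were first studied by Cass \cite{Cass}, in equal characteristic.

Theorem 1 also decides the question for an arbitrary union of Schubert varieties at Iwahori level. The answer has the shape of Reisner's criterion for face rings. In particular it is the same in mixed and in equal characteristic.

\begin{thr}
Let $\Theta$ be a finite lower set for the Bruhat order, all of whose maximal elements have length $n$. The corresponding union of Schubert varieties is Cohen-Macaulay if and only if
$$\widetilde H^i(\Theta_{>v},\FF_p)=0\quad\mbox{for all } v\in\Theta \mbox{ and all } i<n-l(v)-1.$$
\end{thr}

Here $\Theta_{>v}$ stands for the order complex of $\{w\in\Theta\mid w>v\}$, and $\widetilde H^{-1}(\emptyset,\FF_p)=\FF_p$. Finally, we obtain the vanishing theorems of Kodaira and of Grauert-Riemenschneider.

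\begin{coro}
\begin{enumerate}
\item Let $X$ be a Schubert variety or an admissible locus, and let $\mathcal L$ be an ample line bundle on $X$. Then $H^i(X,\mathcal L^{-1})=0$ for $i\neq\dim X$.
\item Let $\pi_0:Z_0\to X_0$ be a finite type model of a Demazure resolution, with $Z_0$ smooth. Then the Cartier operator on $R^i\pi_{0*}\omega_{Z_0}$ is nilpotent for $i>0$.
\end{enumerate}
\end{coro}

Proposition 3 is proved in section 4, and Theorems 1, 2 and 4 in sections 6, 7 and 8. Theorem 1 establishes the perfect form of Zhu's conjecture, but it does not decide whether his finite type models are themselves Cohen-Macaulay. We return to this point in section 9, after proving Corollary 5.

\section{Affine flag variety attached to a reductive group}

Let $k=\overline{\FF}_p$. Let $\breve F$ be a complete discretely valued field with residue field $k$, of either characteristic, and let $G$ be a connected reductive group over $\breve F$. Varieties need not be irreducible. A {\em model} of a variety is a scheme of finite type over $k$ of which it is the perfection. A variety is {\em smooth} if it has a smooth model. Affine spaces and projective lines are understood to be perfected, except when we work with models.

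We begin with the alcoves. The Iwahori-Weyl group
$$\Wt=\Lambda\rtimes W_0=\Waff\rtimes\Omega$$
acts on an apartment $V$ of the adjoint group. Here $\Waff=\check Q\rtimes W_0$ is the affine Weyl group of a reduced root system $R$, the elements $t_\lambda$ with $\lambda\in\Lambda$ act by translations, and $\Omega$ is the stabilizer of the base alcove $A_0$. We take $A_0$ in the dominant chamber $C_0$, with the origin as a special vertex. Let $S\subset S_{\rm aff}$ be the sets of simple reflections of $W_0$ and $\Waff$. The letter $J$ always denotes a subset of $S_{\rm aff}$ which generates a finite group $W_J$. Its longest element is $w_J$, and $w_0=w_S$. A product $w_1\cdots w_r$ in $\Wt$ is {\em reduced} if its length is $\sum l(w_i)$.

\begin{defn}
An element $u\in\Wt$ is {\em $r$-regular} if $|\langle\alpha,u(0)\rangle|\geq r$ for all $\alpha\in R$.
\end{defn}

\begin{lemma}\label{prolong}
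For all $a,b\in\Wt$ and all $r$, there is an $r$-regular $u\in\Waff$ such that $aub$ is reduced.
\end{lemma}

\begin{proof}
Following \cite[\S5]{HN}, say that a gallery goes in the $x$-direction, for $x\in W_0$, if each of its steps crosses a wall towards the side which contains the points deep inside $x(C_0)$. Such a gallery is minimal, and any two alcoves are joined by a gallery in some direction \cite[Lemma 5.3, Corollary 5.6]{HN}.

Choose a gallery from $A_0$ to $aA_0$ in the $x$-direction and one from $A_0$ to $bA_0$ in the $x'$-direction. Since $\Waff=\check Q\rtimes W_0$, we can choose $u\in\Waff$ so that $au$ has linear part $xx'^{-1}$ and $au(0)$ lies as deep inside $x(C_0)$ as we wish. Then $u$ is $r$-regular, and a minimal gallery from $aA_0$ to $auA_0$ goes in the $x$-direction. So does the image under $au$ of the gallery from $A_0$ to $bA_0$. The concatenation of the three galleries is therefore minimal.
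\end{proof}

Let $\Fl_J$ be the perfect affine flag variety for the parahoric subgroup of type $J$, and let $\Fl=\Fl_\emptyset$, with base point $x_0$. These are increasing unions of projective varieties \cite{BS}. The map $\Fl\to\Fl_J$ is an \'etale locally trivial fibration whose fiber is smooth and projective of dimension $l(w_J)$. Two points of $\Fl$ have a relative position $\inv(x,y)\in\Wt$.

By a {\em lower set} we mean a finite subset of $\Wt$ which is closed downwards in the Bruhat order. An example is $[w]=\{v\mid v\leq w\}$. A difference of two lower sets is called {\em locally closed}. For locally closed sets $B_1,\dots,B_r$ we consider the variety
$$Y(B_1,\dots,B_r)=\{(x_1,\dots,x_r)\in\Fl^r\mid \inv(x_{i-1},x_i)\in B_i \mbox{ for all } i\}$$
and its projection $\pi$ to the last factor. We write $w$ for $\{w\}$. Thus $Y(w)$ is an Iwahori orbit, isomorphic to an affine space of dimension $l(w)$. For a lower set $\Theta$ we put $X_\Theta=Y(\Theta)$. The Schubert varieties are the $X_w=X_{[w]}$ and their images in the $\Fl_J$.

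We use the following standard consequences of the Bruhat decomposition and of the \'etale local triviality of the loop group over $\Fl$. For the Witt vector case see \cite[\S1.4]{Zhu} and \cite[\S3]{AGLR}.

\begin{enumerate}
\item[(F1)] $Y(B_1,\dots,B_r)$ is a tower of \'etale locally trivial fibrations with fibers $Y(B_i)$. The trivializations respect the decomposition into Iwahori orbits.
\item[(F2)] If $uv$ is reduced, then $\pi:Y(u,v)\to Y(uv)$ is an isomorphism. If $uw_J$ is reduced, then $Y(u)$ maps isomorphically onto its image in $\Fl_J$.
\item[(F3)] If $\Theta$ is a lower set, then $\pi(Y(u,\Theta))$ meets only orbits indexed by $u\Theta$, and $\pi(Y(\Theta,u))$ meets only orbits indexed by $\Theta u$.
\item[(F4)] For $s\in S_{\rm aff}$ the fibers of $\Fl\to\Fl_{\{s\}}$ are projective lines, called {\em $s$-lines}. On an $s$-line the function $\inv(x,\cdot)$ takes two values $z<zs$, and it takes the value $z$ at exactly one point.
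\end{enumerate}

\section{Cohen-Macaulay perfect schemes}

We write $\dim x$ for the dimension of the closure of a point $x$, and $H^i_x$ for local cohomology at the closed point of the localization at $x$.

\begin{defn}
Let $X$ be a variety of pure dimension $n$. Let $N(X)$ be the set of $x\in X$ such that $H^i_x(\OO_X)\neq0$ for some $i<n-\dim x$. We say $X$ is {\em Cohen-Macaulay} if $N(X)$ is empty.
\end{defn}

It is convenient to dualize this condition. Let $X_0$ be a model, with Frobenius $\Fr$ and with the dualizing complex $\omega^\bullet$ obtained from $k$. For a bounded coherent complex $M$ on $X_0$, put
$$D^j(M)=\mathcal H^{-j}R\mathcal Hom(M,\omega^\bullet).$$
By Grothendieck duality, a morphism $\varphi:M\to\Fr_*M$ induces {\em Cartier operators} $\kappa:\Fr_*D^j(M)\to D^j(M)$. By a lemma of Gabber \cite[Proposition 2.14]{BB}, the images of the iterates $\kappa^e$ are independent of $e$ for large $e$. We denote this stable image by $\underline D^j(M)$. It is a coherent subsheaf on which $\kappa$ is surjective, and its stalk at $x$ vanishes exactly when $\kappa$ is nilpotent on $D^j(M)_x$.

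\begin{lemma}\label{dual}
The direct limit of $H^i_x(M)$ along $\varphi$ vanishes if and only if $\underline D^{i+\dim x}(M)_x=0$.
\end{lemma}

\begin{proof}
By local duality, $H^i_x(M)$ is the Matlis dual of $D^{i+\dim x}(M)_x$, and $\varphi$ is dual to $\kappa$. If the stable image vanishes at $x$, then $\varphi$ is nilpotent. Otherwise its dual is a nonzero quotient of $H^i_x(M)$ on which $\varphi$ is injective.
\end{proof}

\begin{lemma}\label{locus}
The set $N(X)$ is closed, and its formation commutes with \'etale base change. If $T$ is smooth and equidimensional, then $N(X\times T)=N(X)\times T$.
\end{lemma}

\begin{proof}
By Lemma \ref{dual}, $N(X)$ is the union of the supports of the sheaves $\underline D^j(\OO_{X_0})$ for $j<n$. This gives the first two assertions, and reduces the third to $T=\mathbb A^1$. In that case $D^{j+1}$ of the product is $D^j\boxtimes\omega_{\mathbb A^1}$, and the Cartier operator of $\omega_{\mathbb A^1}$ is surjective.
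\end{proof}

In particular, if $X_\Theta$ is equidimensional, then $N(X_\Theta)$ is closed and Iwahori-stable. Its irreducible components are therefore Schubert varieties.

We pass between \'etale and coherent cohomology by means of the Riemann-Hilbert functor of \cite{BL}; see in particular \S10.5 there, and also \cite{BBLSZ}.

\begin{theorem}\label{RH} ({\bf Bhatt-Lurie})
For each variety $X$ there is a t-exact functor $\RH$ from bounded constructible complexes of \'etale $\FF_p$-sheaves on $X$ to quasi-coherent complexes on $X$. It sends $\FF_p$ to $\OO_X$, and it commutes with derived pullback and with derived direct image under proper morphisms.
\end{theorem}

Thus $\RH$ sends the constant sheaf on a closed subvariety $Z$ to $\OO_Z$. It sends the extension by zero of $\FF_p$ from $X-Z$ to the ideal of $Z$.

Recall finally that proper base change and the projection formula for $Rf_!$ hold with coefficients in $\FF_p$, and that
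$$R\Gamma(\mathbb P^1,\FF_p)=\FF_p,\qquad R\Gamma_c(\mathbb A^1,\FF_p)=0.$$

\section{Affine morphisms and contractions of lines}

We show that two kinds of morphisms cannot hide a failure of the Cohen-Macaulay property.

\begin{lemma}\label{affine}
Let $f:U\to Y$ be an affine morphism of varieties, with $U$ of pure dimension $n$. Put $M=\RH(Rf_!\FF_p)$.
\begin{enumerate}
\item If $U$ is Cohen-Macaulay, then $H^i_y(M)=0$ whenever $i+\dim y<n$.
\item Let $\eta$ be a generic point of $N(U)$ and let $y=f(\eta)$. If $\dim y=\dim\eta$, then $H^i_y(M)\neq0$ for some $i$ with $i+\dim y<n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $Y$ is affine. Choose a model $U_0={\rm Spec}\,A\to{\rm Spec}\,B$ of $f$. Embed $U_0$ as a closed subscheme of an affine space over $B$, and let $X_0$ be its schematic closure in the corresponding projective space. The hyperplane at infinity cuts out an ample effective Cartier divisor $H$ on $X_0$, with complement $U_0$.

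Write $D^j=D^j(\OO_{X_0})$. By the projection formula, $\kappa$ induces maps
\begin{equation}\label{poles}
\Fr_*(D^j(pmH))\to D^j(mH)
\end{equation}
for all $m$. Fix $m\geq1$ so large that, for every $j$,
\begin{itemize}
\item[(i)] $D^j(mH)$ has no higher cohomology on $X_0$;
\item[(ii)] the equation of $mH$ kills all local sections of $D^j$ supported on $H$.
\end{itemize}

Consider the Frobenius structure
$$\OO(-mH)\to\Fr_*\OO(-pmH)\to\Fr_*\OO(-mH).$$
Its direct limit is the ideal of $H$ in the perfection of $X_0$. Put $M_0=R\Gamma(X_0,\OO(-mH))$. By Theorem \ref{RH}, $H^i_y(M)$ is the direct limit of $H^i_y(M_0)$ along Frobenius. By Grothendieck duality and (i),
$$D^j(M_0)=\Gamma(X_0,D^j(mH)).$$
The Cartier operator of this module comes from the map of sheaves $\kappa_m$ obtained by composing $D^j(mH)\to D^j(pmH)$ with (\ref{poles}). In view of Lemma \ref{dual}, we must decide whether $\kappa_m$ is nilpotent on $D^j(M_0)_y$ for $j<n$.

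Suppose $U$ is Cohen-Macaulay and $j<n$. Then $\kappa$ is nilpotent on $D^j|_{U_0}$, so some iterate of $\kappa_m$ has image supported on $H$. By (ii) the next iterate is zero. This proves (1).

In the situation of (2), choose $j<n$ such that $\eta$ lies in the support of $\underline D^j$. It is a generic point of this support. The residue field of $\eta$ is finite over that of $y$, so $\eta$ is also a closed point of ${\rm Spec}(A\otimes_BB_y)$. Hence it is an isolated point of the support of $\Gamma(U_0,\underline D^j)_y$. The stalk $E=\underline D^j_\eta$ is therefore a direct summand of this module. It is nonzero, it has finite length over $B_y$, and $\kappa(E)=E$.

For $m'\geq1$ let $E_{m'}$ be the image of $\Gamma(X_0,D^j(m'H))_y$ in $\Gamma(U_0,D^j)_y$. These $B_y$-submodules increase and exhaust the whole module, so $E\subset E_{p^em}$ for some $e$. By (\ref{poles}),
$$E=\kappa^e(E)\subset E_m.$$
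Thus $\kappa$ is not nilpotent on $E_m$. Since $E_m$ is a quotient of $D^j(M_0)_y$, this proves (2).
\end{proof}

\noindent{\em Proof of Proposition 3.}
Suppose $\dim f(Z)=\dim Z$. Apply Lemma \ref{affine}(2) to $f$ and the generic point of $Z$, and apply Lemma \ref{affine}(1) to $f'$. The conclusions contradict each other. \hfill$\square$

\begin{lemma}\label{lines}
Let $\pi:X'\to X$ be a proper morphism of varieties of pure dimension $n$, such that the fiber over each closed point is a point or a projective line. Let $\eta\in N(X')$, and suppose
$$\dim\pi(\eta)=\dim\eta=\dim N(X').$$
Then $\pi(\eta)\in N(X)$.
\end{lemma}

\begin{proof}
We have $R\pi_*\FF_p=\FF_p$, and so $R\pi_*\OO_{X'}=\OO_X$ by Theorem \ref{RH}. Put $y=\pi(\eta)$ and $c=n-\dim y$. Localize $X$ at $y$, and let $E$ be the fiber over $y$. Then $H^i_y(\OO_X)=H^i_E(X',\OO)$.

Each $x\in E$ has $\dim y\leq\dim x\leq\dim y+1$. By hypothesis the closed set $Z=E\cap N(X')$ contains only points with $\dim x=\dim y$. So it is a finite set of closed points of $E$, one of which is $\eta$. At every $x\in E-Z$ we have $H^i_x(\OO)=0$ for $i<c-1$. Filtering by the dimension of supports, we get
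$$H^i_{E-Z}(X'-Z,\OO)=0\quad\mbox{for } i<c-1.$$
Therefore $H^i_Z(X',\OO)\to H^i_E(X',\OO)$ is injective for $i<c$. The source has the direct summand $H^i_\eta(\OO)$, which is nonzero for some $i<c$.
\end{proof}

\section{Convolution with a distant alcove}

For a locally closed $B\subset\Wt$, let $\KK_B$ be the constant sheaf $\FF_p$ on $\{\inv\in B\}$, extended by zero to $\Fl\times\Fl$. We compose such kernels by the associative rule
$$\KK*\KK'=Rp_{13!}(p_{12}^*\KK\otimes p_{23}^*\KK').$$
Once the first coordinate is restricted to a closed subvariety of $\Fl$, everything takes place on varieties.

The restriction of $\KK_{B_1}*\cdots*\KK_{B_r}$ to $\{x_0\}\times\Fl$ is $R\pi_!\FF_p$, for $\pi:Y(B_1,\dots,B_r)\to\Fl$. Its stalk at a pair of closed points depends only on their relative position $z$, and we call it the stalk at $z$. Interchanging the two factors of $\Fl\times\Fl$ reverses the order of a product and replaces each $B$ by $B^{-1}$. Hence each identity below has a mirror image.

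\begin{lemma}\label{rules}
\begin{enumerate}
\item If $uv$ is reduced, then $\KK_u*\KK_v\cong\KK_{uv}$. If $uw_J$ is reduced, then $\KK_u*\KK_{W_J}\cong\KK_{uW_J}$.
\item If $\Theta$ is a lower set and $s\in S_{\rm aff}$, then
$$\KK_\Theta*\KK_{[s]}\cong\KK_{\Theta\cup\Theta s},\qquad \KK_\Theta*\KK_s\cong\KK_{\Theta s-\Theta}.$$
\item If $\Theta$ is a lower set, then $\KK_\Theta*\KK_{W_J}\cong\KK_{\Theta W_J}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (F2). By (F4), the proper map which defines $\KK_\Theta*\KK_{[s]}$ has image $\{\inv\in\Theta\cup\Theta s\}$, and its nonempty fibers are points or lines. This gives the first formula in (2). Under it, the map $\KK_{[s]}\to\KK_1$ induces the restriction $\KK_{\Theta\cup\Theta s}\to\KK_\Theta$, and the second formula follows. For (3), iterate the first formula along a reduced expression of $w_J$.
\end{proof}

We shall use Proposition 3 in the following form.

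\begin{lemma}\label{test}
Let $\Theta$ be a lower set with $X_\Theta$ of pure dimension $n$. Suppose that $u,a,b\in\Wt$ and $J$ satisfy
$$\KK_u*\KK_\Theta\cong\KK_a*\KK_b*\KK_{W_J},\qquad l(u)+n=l(a)+l(b)+l(w_J).$$
If $X_v$ is an irreducible component of $N(X_\Theta)$, then $uv$ is not reduced.
\end{lemma}

\begin{proof}
Put $U=Y(u,\Theta)$ and $U'=Y(a,b,W_J)$. By (F1) they have the same pure dimension, and $U'$ is Cohen-Macaulay. They are closed in $Y(u)\times\Fl$ and $Y(a,b)\times\Fl$ respectively. Since $Y(u)$ and $Y(a,b)$ are affine, both maps $\pi$ are affine morphisms.

By Lemma \ref{locus}, $Y(u,[v])$ is an irreducible component of $N(U)$. If $uv$ were reduced, then $\pi$ would be injective on its dense open subset $Y(u,v)$. This is excluded by Proposition 3.
\end{proof}

To verify the hypothesis of Lemma \ref{test} we need to compute stalks. Fix a reduced expression $w=\tau s_1\cdots s_l$ with $\tau\in\Omega$. For $z\in\Wt$, put $z_0=z\tau$, let $z_i$ be the shorter of $z_{i-1}$ and $z_{i-1}s_i$, and write $z\triangleleft w=z_l$. The next lemma is an Iwahori version of the vanishing on semi-infinite orbits used by Cass and P\'epin \cite{CP}.

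\begin{lemma}\label{greedy}
We have $R\Gamma_c(Y(u)\cap zX_w,\FF_p)=0$ unless $u=z\triangleleft w$.
\end{lemma}

\begin{proof}
We use induction on $l$. If $l=0$, then $zX_w$ is a single point of $Y(z\tau)$. Otherwise write $w=w's$ with $s=s_l$, let $q:\Fl\to\Fl_{\{s\}}$ be the projection, and put $P=q(zX_{w'})$. Then $zX_w=q^{-1}(P)$, and the fibers of $zX_{w'}\to P$ are points or lines.

Consider a pair $u<us$, and put $P_u=P\cap q(Y(u))$. The map $Y(us)\cap zX_w\to P_u$ has affine lines as fibers, so its source has no compactly supported cohomology. The map $Y(u)\cap zX_w\to P_u$ is an isomorphism, and
$$R\Gamma_c(P_u,\FF_p)=R\Gamma_c\big((Y(u)\cup Y(us))\cap zX_{w'},\FF_p\big).$$
By induction the right side vanishes unless $z\triangleleft w'\in\{u,us\}$, that is, unless $z\triangleleft w=u$.
\end{proof}

\begin{prop}\label{distant}
Let $x\in\Wt$ be such that $xw_0$ is reduced. There is an $r$ such that, for every $r$-regular $u$ with $uxw_0$ reduced,
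$$\KK_u*\KK_{[xw_0]}\cong\KK_{ux}*\KK_{W_0}\cong\KK_{uxW_0}.$$
\end{prop}

\begin{proof}
The set $B=[xw_0]-xW_0$ is a lower set. Using Lemma \ref{rules}(1) we get a morphism
$$\KK_{uxW_0}\cong\KK_u*\KK_{xW_0}\longrightarrow\KK_u*\KK_{[xw_0]}$$
with cone $\KK_u*\KK_B$. By (F3) the cone has no stalks outside $uB$, so the morphism is an isomorphism on the coset $uxW_0$. It is therefore enough to show that the target has nonzero stalks on at most one coset $zW_0$.

Put $w=(xw_0)^{-1}$. The stalk of the target at $z$ is $R\Gamma_c(Y(u)\cap zX_w,\FF_p)$. It depends only on $zW_0$, so we may take $z=t_\nu$ with $\nu\in\Lambda$. Suppose it is nonzero. Then $z\in u[xw_0]$ by (F3), so the distance from $z(0)$ to $u(0)$ is bounded in terms of $x$. For large $r$, the alcove $z^{-1}A_0$ thus lies deep inside the chamber opposite to that of $u(0)$.

Now consider the elements $y_i=z^{-1}z_i$ which occur in the definition of $z\triangleleft w$. We have $y_0=\tau$. Of the two adjacent alcoves $y_{i-1}A_0$ and $y_{i-1}s_iA_0$, the alcove $y_iA_0$ is the one on the same side of their common wall as $z^{-1}A_0$. Only the finitely many walls of the alcoves $yA_0$ with $y\leq w$ are involved. For large $r$, the side of each of these walls on which $z^{-1}A_0$ lies is determined by the chamber of $u(0)$. Hence $y_l$ does not depend on $z$. Lemma \ref{greedy} gives $u=zy_l$, and this determines $z$.
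\end{proof}

\section{Proof of Theorem 1}

The inverse image in $\Fl$ of a Schubert variety in $\Fl_J$ is a Schubert variety. By Lemma \ref{locus} it therefore suffices to treat the $X_w$. After translating by $\Omega$ we may assume $w\in\Waff$.

Call a pair $(v,w)$ of elements of $\Waff$ {\em bad} if $X_v\subset N(X_w)$. Call it {\em minimal} if, in addition, $l(w)-l(v)$ is as small as possible among all bad pairs. In that case $X_v$ is an irreducible component of $N(X_w)$ of the largest dimension. The next lemma allows us to move a minimal pair to a place where Proposition \ref{distant} applies.

\begin{lemma}\label{move}
Let $(v,w)$ be a minimal bad pair, and let $u,u'\in\Waff$ be such that $uvu'$ is reduced. Then $uwu'$ is reduced, and $(uvu',uwu')$ is a minimal bad pair.
\end{lemma}

\begin{proof}
By induction it is enough to multiply by one simple reflection $s$.

Suppose $vs>v$. If $ws<w$, then $X_w$ is a $\mathbb P^1$-bundle over its image in $\Fl_{\{s\}}$. By Lemma \ref{locus}, $N(X_w)$ is then a union of $s$-lines, so it contains $X_{vs}$. This contradicts minimality, and hence $ws>w$. By (F4), the fibers of
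$$\pi:Y([w],[s])\to X_{ws}$$
are points or lines. By (F1) and Lemma \ref{locus}, the non-Cohen-Macaulay locus of the source has dimension $l(v)+1$ and contains $Y(v,s)$. The latter maps isomorphically onto $Y(vs)$. Lemma \ref{lines} shows that $(vs,ws)$ is bad. It is minimal because the difference of the lengths has not changed.

Suppose $sv>v$. If $sw<w$, then the parahoric subgroup of type $\{s\}$ acts on $X_w$ and preserves $N(X_w)$. Thus $X_{sv}\subset N(X_w)$, again a contradiction. Hence $sw>w$, and we apply Lemma \ref{lines} in the same way to $\pi:Y([s],[w])\to X_{sw}$.
\end{proof}

\noindent{\em Proof of Theorem 1.}
Suppose there is a bad pair, and choose a minimal one $(v,w)$. By Lemma \ref{prolong} there is a $u'\in\Waff$ such that $vu'w_0$ is reduced. By Lemma \ref{move} we may replace $(v,w)$ by $(vu'w_0,wu'w_0)$. So we may assume that $w$ is a reduced product $xw_0$.

Let $r$ be as in Proposition \ref{distant}. By Lemma \ref{prolong} there is an $r$-regular $u\in\Waff$ such that $uv$ is reduced. Then $uxw_0$ is reduced by Lemma \ref{move}, and so
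$$\KK_u*\KK_{[w]}\cong\KK_{ux}*\KK_{W_0}.$$
Lemma \ref{test}, with $a=ux$, $b=1$ and $J=S$, now says that $uv$ is not reduced. This is a contradiction. \hfill$\square$

\section{Admissible loci}

A conjugacy class of geometric coweights determines a $W_0$-orbit in $\Lambda$. In this section we let $\mu$ denote an {\em antidominant} element of that orbit, and we put
$$\Theta=\Adm(\mu)=\bigcup_{\lambda\in W_0\mu}[t_\lambda].$$
All these translations have the same length $d$. The admissible locus of level $J$ is the image of $X_\Theta$ in $\Fl_J$. Its inverse image in $\Fl$ is $X_{\Theta W_J}$.

We need one property of $\Theta$. It is due to He \cite{He}, and was reproved by Haines and He \cite[Theorem 1.3]{HH} using the cones of \cite{HN}.

\begin{theorem}\label{central} ({\bf He})
For every $J$ we have $W_J\Theta=W_J\Theta W_J=\Theta W_J$.
\end{theorem}

The references give the second equality. The first follows from it by taking inverses, since $\Theta^{-1}$ is the admissible set of $-\mu$.

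\begin{lemma}\label{pure}
The variety $X_{\Theta W_J}$ has pure dimension $d+l(w_J)$. The product $t_\mu w_0$ is reduced, and $\Theta W_0=[t_\mu w_0]$.
\end{lemma}

\begin{proof}
By Theorem \ref{central}, $\Theta W_J$ is the lower set generated by the double cosets $W_Jt_\lambda W_J$ with $\lambda\in W_0\mu$. After conjugating $t_\lambda$ by $W_J$, we may assume that the vector parts of the simple affine roots in $J$ are nonpositive on $\lambda$. Then $t_\lambda w_J$ is reduced. Every element of the double coset has the form $t_{\lambda'}w$ with $\lambda'\in W_0\mu$ and $w\in W_J$, so it has length at most $d+l(w_J)$. Hence $t_\lambda w_J$ is the maximal element of the double coset. For $J=S$ there is only one double coset, and we can take $\lambda=\mu$.
\end{proof}

\begin{lemma}\label{commute}
For every $u\in\Waff$ we have $\KK_u*\KK_\Theta\cong\KK_\Theta*\KK_u$.
\end{lemma}

\begin{proof}
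By Lemma \ref{rules}(1) we may assume that $u=s$ is a simple reflection. By Lemma \ref{rules}(2) and its mirror image, the two sides are $\KK_{s\Theta-\Theta}$ and $\KK_{\Theta s-\Theta}$. They agree by Theorem \ref{central} for $J=\{s\}$.
\end{proof}

\begin{prop}\label{translate}
Let $\xi\in\check Q$ be antidominant and sufficiently regular. Then
$$\KK_{t_\xi}*\KK_\Theta\cong\KK_{t_{\xi+\mu}}.$$
\end{prop}

\begin{proof}
Put $\KK=\KK_{t_\xi}*\KK_\Theta$, and suppose its stalk at $z$ is nonzero. By (F3) and Lemma \ref{commute}, we can write $z=t_\xi y=y't_\xi$ with $y,y'\in\Theta$. Evaluating at the origin, we see that the linear part of $y'$ moves $\xi$ by a distance bounded in terms of $\mu$. Since $\xi$ is sufficiently regular, this linear part is trivial. So $z=t_\nu$ with $\nu$ close to $\xi$. In particular $\nu$ is antidominant, and $t_\nu$ is the minimal element of $t_\nu W_0$.

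The stalk of $\KK*\KK_{W_0}$ at $t_\nu$ is the cohomology of $\KK|_{\{x_0\}\times\Fl}$ on the corresponding fiber of $\Fl\to\Fl_S$. The coset $t_\nu W_0$ contains only one translation, and by (F2) the fiber contains exactly one point of $Y(t_\nu)$. Hence $\KK$ and $\KK*\KK_{W_0}$ have the same stalk at $t_\nu$. On the other hand, $t_\xi t_\mu w_0$ is reduced. Lemmas \ref{rules}(3) and \ref{pure} and Proposition \ref{distant} give
$$\KK*\KK_{W_0}\cong\KK_{t_\xi}*\KK_{[t_\mu w_0]}\cong\KK_{t_{\xi+\mu}W_0}.$$
We conclude that $\nu=\xi+\mu$.

Finally, $\Theta-\{t_\mu\}$ is a lower set, so there is a morphism
$$\KK_{t_{\xi+\mu}}\cong\KK_{t_\xi}*\KK_{t_\mu}\to\KK.$$
By (F3) it is an isomorphism at $t_{\xi+\mu}$, and we have just seen that all other stalks vanish.
\end{proof}

\noindent{\em Proof of Theorem 2.}
By Lemmas \ref{locus} and \ref{pure}, it suffices to prove that $N(X_{\Theta W_J})$ is empty. Suppose $X_v$ is one of its irreducible components. Fix $\xi$ as in Proposition \ref{translate}. By Lemma \ref{prolong} there is a $b\in\Waff$ such that $t_\xi bv$ is reduced. Put $u=t_\xi b$. Then
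\begin{align*}
\KK_u*\KK_{\Theta W_J}&\cong\KK_{t_\xi}*\KK_b*\KK_\Theta*\KK_{W_J}\\
&\cong\KK_{t_\xi}*\KK_\Theta*\KK_b*\KK_{W_J}\\
&\cong\KK_{t_{\xi+\mu}}*\KK_b*\KK_{W_J},
\end{align*}
by Lemma \ref{rules}, Lemma \ref{commute} and Proposition \ref{translate} respectively. Since $l(t_{\xi+\mu})=l(t_\xi)+d$, the condition on lengths in Lemma \ref{test} holds. That lemma says that $uv$ is not reduced, contrary to the choice of $b$. \hfill$\square$

\section{Unions of Schubert varieties}

In this section we deduce Theorem 4 from Theorem 1. Let $\Theta$ be a lower set with $X_\Theta$ of pure dimension $n$. Put
$$C^j=\bigoplus_{v_0<\cdots<v_j}\OO_{X_{v_0}},$$
the sum being over chains in $\Theta$. The alternating sums of the restriction maps make $C^\bullet$ into a complex.

\begin{lemma}
The complex $C^\bullet$ is a resolution of $\OO_{X_\Theta}$.
\end{lemma}

\begin{proof}
Form the same complex with the constant sheaves $\FF_p$ on the $X_{v_0}$. Its stalk at a point of $Y(z)$ is the cochain complex of the poset $\Theta_{\geq z}$, which has a smallest element. So it resolves the constant sheaf on $X_\Theta$. Now apply the exact functor $\RH$.
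\end{proof}

\noindent{\em Proof of Theorem 4.}
The chains with $l(v_0)\leq m$ span a subcomplex of $C^\bullet$. The graded pieces of this filtration are direct sums of complexes $C_v$, one for each $v\in\Theta$, spanned by the chains with $v_0=v$. In the derived category,
$$C_v\cong\bigoplus_i\OO_{X_v}\otimes\widetilde H^i(\Theta_{>v},\FF_p)[-i-1].$$
Let $\delta$ be the smallest value of $l(v)+i+1$ over the pairs $(v,i)$ with $\widetilde H^i(\Theta_{>v},\FF_p)\neq0$. Taking $v$ maximal shows that $\delta\leq n$. The condition in the theorem says that $\delta=n$.

By Theorem 1, $H^j_x(C_v)=0$ for all $v$, all points $x$ and all $j<\delta-\dim x$. If $\delta=n$, it follows that $X_\Theta$ is Cohen-Macaulay.

Suppose $\delta<n$, and let $(v,i)$ attain the minimum. Localize at the generic point $x$ of $X_v$. Only the $C_{v'}$ with $v'\geq v$ survive, so $C_v$ becomes a subcomplex of $C^\bullet$. For $j=i+1=\delta-\dim x$ we have $H^j_x(C_v)\neq0$ and $H^{j-1}_x(C^\bullet/C_v)=0$. Hence $H^j_x(\OO_{X_\Theta})\neq0$, and $x\in N(X_\Theta)$. \hfill$\square$

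\begin{Remark}
At Iwahori level, Theorem 2 can also be obtained from Theorem 4 and the shellability of $\Adm(\mu)$ proved in \cite{HSY}. The proof in section 7 uses neither shellability nor Theorem 1.
\end{Remark}

\section{Remarks on models of finite type}

We first translate the main theorems into the statements of Corollary 5.

\medskip
\noindent{\em Proof of Corollary 5.}
For (1), let $n=\dim X$, and choose a projective model $X_0$ on which $\mathcal L$ descends to an ample line bundle $\mathcal L_0$. Then $H^i(X,\mathcal L^{-1})$ is the direct limit of the groups $H^i(X_0,\mathcal L_0^{-p^e})$ along Frobenius. These vanish for $i>n$. For large $e$, Serre vanishing and duality identify their duals with
$$H^0(X_0,D^i(\OO_{X_0})\otimes\mathcal L_0^{p^e}),$$
and the transition maps are induced by $\kappa$. By Theorems 1 and 2 and Lemma \ref{dual}, $\kappa$ is nilpotent on $D^i(\OO_{X_0})$ for $i<n$.

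For (2), the Demazure resolution attached to a reduced expression $w=s_1\cdots s_n$ is $\pi:Y([s_1],\dots,[s_n])\to X_w$. By Lemma \ref{rules}(2) and Theorem \ref{RH}, $R\pi_*\OO=\OO_{X_w}$. So the direct limit of $M=R\pi_{0*}\OO_{Z_0}$ along Frobenius is $\OO_{X_w}$. Grothendieck duality gives $D^{n-i}(M)=R^i\pi_{0*}\omega_{Z_0}$, and we conclude by Theorem 1 and Lemma \ref{dual}. \hfill$\square$

\medskip
Let $X_0$ be any model of a Schubert variety or of an admissible locus. Theorems 1 and 2 say that Frobenius is nilpotent on the local cohomology of $X_0$ below the top degree. If $X_0$ is Frobenius split, then Frobenius is also injective there, and $X_0$ is Cohen-Macaulay in the usual sense. In equal characteristic this gives a uniform derivation of the Cohen-Macaulay property of special fibers of local models from their Frobenius splitting.

In mixed characteristic two stronger statements are not proved here. We do not know whether Frobenius is injective on the lower local cohomology of Zhu's models. By Theorem 1, this injectivity is now equivalent to the Cohen-Macaulay part of his conjecture. Nor do we know whether every Witt vector Schubert variety is $\varphi$-rational in the sense of \cite{CL}. By the characterizations given there, Theorem 1 says that the sheaf $\FF_p[l(w)]$ on $X_w$ is perverse, whereas $\varphi$-rationality would say that it is also simple.

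\end{document}
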